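\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{hyperref}

\title{Inverse Spectral Problems for Manifolds Collapsing with a Lower Curvature Bound: Uniqueness and Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\vk}{\varkappa}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\fM}{{\mathfrak M}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
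\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study Gel'fand's problem of recovering a space from its heat kernel on a small ball. We prove that the problem is stable in the class of closed $n$-dimensional Riemannian manifolds with diameter bounded above and sectional curvature bounded below. No upper curvature bound and no lower volume bound is assumed. The limits of such manifolds are Alexandrov spaces with a measure, and their singular points may be dense. We prove uniqueness for all these limits, and for all compact Alexandrov spaces with Hausdorff measure. The main step is unique continuation for the wave equation on these spaces in the optimal time.
\end{abstract}

\section{Introduction}

\subsection{Inverse problems under a lower curvature bound}

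Let $M$ be a closed connected Riemannian manifold with normalized volume measure $\mu_M=dV/{\rm Vol}(M)$. Let $\Delta_M\ge0$ be its Laplacian, and let $H(x,y,t)$ be the kernel of $e^{-t\Delta_M}$ with respect to $\mu_M$. Fix a ball $B(p,r)\subset M$, a dense sequence $(z_\alpha)$ in the ball, and a dense sequence $(t_\ell)$ in $\R_+$. The numbers
\[
H(z_\alpha,z_\beta,t_\ell)
\]
are called the pointwise heat data. They can be computed from the eigenvalues of $\Delta_M$ and the restrictions of the eigenfunctions to the ball. The following is the interior form of Gel'fand's inverse problem \cite{Gel}.

\begin{problem}\label{prob1}
Is $M$ determined up to isometry by its pointwise heat data? Do small errors in the data cause only small errors in $M$?
\end{problem}

For smooth manifolds, uniqueness follows from the boundary control method of Belishev and Kurylev \cite{Bel,BK} and the unique continuation theorem of Tataru \cite{Tat}. Stability needs geometric a priori bounds, since a large part of a manifold can be hidden behind a thin neck. Anderson, Katsuda, Kurylev, Lassas and Taylor \cite{AKKLT} proved stability under a two-sided bound for the Ricci curvature and bounds for the diameter and injectivity radius. Double logarithmic estimates under bounded geometry were obtained in \cite{BKL,BILL}. Kurylev, Lassas, Lu and Yamaguchi \cite{KLLY} allowed the manifolds to collapse, assuming only a diameter bound and a two-sided bound for the sectional curvature; see \cite{LLY} for estimates on orbifolds. Recently Honda and Lu \cite{HL} proved uniqueness for compact ${\rm RCD}(K,N)$ spaces that contain a weakly convex open set of full measure which is a weighted Lipschitz Riemannian manifold. They deduced stability for non-collapsed manifolds with a two-sided Ricci bound.

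In each of these stability theorems the curvature is bounded from above. This bound gives the limit spaces a large open subset on which the metric is at least Lipschitz, so that Tataru's theorem can be applied there. The compactness of the class and the convergence of heat kernels, on the other hand, need only a lower bound. Denote by $\fM(n,\Lambda,D)$ the class of pointed closed connected manifolds $(M,p,\mu_M)$ with
\begin{equation}\label{class}
\dim M=n,\qquad \sec_M\ge-\Lambda^2,\qquad \diam M\le D .
\end{equation}

\begin{problem}\label{prob2}
Is Problem \ref{prob1} stable in the class $\fM(n,\Lambda,D)$?
\end{problem}

This is the sectional curvature case of \cite[Problem A]{HL}, where the same question is asked for a lower Ricci bound. Let $\overline{\fM}(n,\Lambda,D)$ be the closure of the class in the pointed measured Gromov--Hausdorff topology. It is compact, and we fix a metric $d_{pmGH}$ inducing its topology. Its elements are Alexandrov spaces of dimension $k\le n$ with a probability measure. A point of such a space is \emph{regular} if its tangent cone is $\R^k$.

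The difficulty is that the singular points can be dense, as happens already for convex surfaces \cite{OS}. Then no open subset is a manifold with a continuous Riemannian metric. In Euclidean space, unique continuation can fail even for H\"older continuous coefficients \cite{Man}. Deng and Zhao \cite{DZ} proved weak unique continuation for harmonic functions on ${\rm RCD}(K,2)$ spaces, and showed that strong unique continuation fails on some ${\rm RCD}$ spaces.

We work with the following class of spaces.

\begin{definition}\label{def-adm}
Let $X$ be a compact Alexandrov space of finite dimension $k$, possibly with boundary, and let $\mu$ be a probability measure on $X$ with full support. We call $(X,\mu)$ \emph{admissible} if
\begin{itemize}
\item[(1)] $(X,d,\mu)$ is an ${\rm RCD}(K,N)$ space for some $K\in\R$ and $N<\infty$;
\item[(2)] for every $\e>0$, each regular point has a neighborhood on which $c\,\cH^k\le\mu\le(1+\e)c\,\cH^k$ for some constant $c>0$.
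\end{itemize}
\end{definition}

Every compact Alexandrov space with its normalized Hausdorff measure $\cH^k$ is admissible, by \cite{Pet2,ZZ,KMS}. We show in Proposition \ref{prop-density} that every element of $\overline{\fM}(n,\Lambda,D)$ is admissible. On an admissible space, $\Delta_X\ge0$ denotes the operator associated with the form $\int|\nabla u|^2d\mu$, and $H$ denotes its heat kernel.

\subsection{Main results}

The first result is uniqueness.

\begin{theorem}\label{thm-unique}
Let $(X,p,\mu)$ and $(X',p',\mu')$ be pointed admissible spaces; for instance, elements of $\overline{\fM}(n,\Lambda,D)$, or compact Alexandrov spaces with normalized Hausdorff measure. Let $(z_\alpha)_{\alpha\ge0}$ and $(z'_\alpha)_{\alpha\ge0}$ be dense sequences in $B_X(p,r)$ and $B_{X'}(p',r)$ with $z_0=p$ and $z_0'=p'$, and let $(t_\ell)$ be dense in $\R_+$. If
\[
H(z_\alpha,z_\beta,t_\ell)=H'(z'_\alpha,z'_\beta,t_\ell)\quad\text{for all }\alpha,\beta,\ell,
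\]
then there is an isometry $F:X\to X'$ with $F_*\mu=\mu'$ and $F(z_\alpha)=z'_\alpha$ for all $\alpha$.
\end{theorem}

The second result answers Problem \ref{prob2}. It removes the upper curvature bound from the stability theorem of \cite{KLLY}.

\begin{theorem}\label{thm-stable}
For all $n$ and $r,\Lambda,D>0$ there is a continuous increasing function $\omega:[0,1)\to[0,\infty)$ with $\omega(0)=0$ and the following property. Let $(X,p,\mu)$ and $(X',p',\mu')$ belong to $\overline{\fM}(n,\Lambda,D)$, and let $0<\delta<1$. Let $(z_\alpha)_{\alpha=0}^A$ and $(z'_\alpha)_{\alpha=0}^A$ be $\delta$-nets in $B_X(p,r)$ and $B_{X'}(p',r)$ with $z_0=p$ and $z'_0=p'$, and let $(t_\ell)$ be a $\delta$-net in $(\delta,\delta^{-1})$. If
\begin{equation}\label{close}
|H(z_\alpha,z_\beta,t_\ell)-H'(z'_\alpha,z'_\beta,t_\ell)|<\delta\quad\text{for all }\alpha,\beta,\ell,
\end{equation}
then $d_{pmGH}\big((X,p,\mu),(X',p',\mu')\big)<\omega(\delta)$.
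\end{theorem}

Both theorems rest on the following extension of Tataru's theorem.

\begin{theorem}\label{thm-uc}
Let $(X,\mu)$ be admissible, let $V\subset X$ be open and non-empty, and let $T>0$. For $u_0,u_1\in L^2(X)$ put
\[
u(t)=\cos(t\sqrt{\Delta_X})\,u_0+\frac{\sin(t\sqrt{\Delta_X})}{\sqrt{\Delta_X}}\,u_1 .
\]
If $u=0$ in $V\times(-T,T)$, then $u=0$ in $\{(x,t):\ d(x,V)+|t|<T\}$.
\end{theorem}

The function $\omega$ is obtained by compactness and is not explicit. The problem with only a lower Ricci bound is not settled here.

Let us describe the proof of Theorem \ref{thm-uc} and the sources of its ideas. Perelman \cite{Per} observed that in distance coordinates one convex function $\psi$, with small Lipschitz constant, controls the bending of all geodesics. We show that $\psi$ also controls the metric tensor, direction by direction, on every ellipsoid on which $\psi$ is nearly affine. We then add a regularization of $\psi$ to the Carleman weight. The convexity of the weight localizes the solution to such ellipsoids, and there the discontinuous coefficients are a small perturbation of constant ones.

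Localization to convex sets goes back to Wolff \cite{Wol}, and weights convexified according to the coefficients were used by Koch and Tataru \cite{KT}. Our regularization is the Legendre transform of a logarithmic Laplace transform, which is the construction behind the entropic barrier of Bubeck and Eldan \cite{BE}. The local norms are of H\"ormander's type \cite{Hor}; norms of the same order were used for rough conductivities by Haberman and Tataru \cite{HT}. The Gaussian transform in time comes from Robbiano \cite{Rob} and Tataru \cite{Tat}.

\subsection{Plan of the exposition}

Section \ref{sec-basic} collects the known results that we use. In Section \ref{sec-density} we prove that limit measures are admissible. Section \ref{sec-chart} describes the metric and the measure in distance coordinates. Section \ref{sec-local} is purely Euclidean, and proves local unique continuation for coefficients of this kind. Theorems \ref{thm-uc} and \ref{thm-unique} are proved in Section \ref{sec-inverse}, and Theorem \ref{thm-stable} in Section \ref{sec-stability}.

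\section{Basic results on spaces with a lower curvature bound}\label{sec-basic}

A geodesic is a shortest path with constant speed. We write $\vk$ for positive quantities which tend to $0$ with a parameter $\e$ and depend otherwise only on the dimensions. The Euclidean Laplacian $\sum_j\p_j^2$ on $\R^k$ is denoted by $\Delta_0$. Repeated upper and lower indices are summed from $1$ to $k$.

\subsection{Alexandrov spaces}

Let $X$ be an Alexandrov space of dimension $k\ge1$. For (A1) and (A3) see \cite{BGP,AKP}.

\begin{itemize}
\item[(A1)] Geodesics do not branch. Along unit speed geodesics at distance at least $s$ from a point $a$, the second derivative of $d(a,\cdot)$ is at most $L$, where $L$ depends only on $s$ and the curvature bound. The one-sided derivative of $d(a,\cdot)$ at $x\ne a$ along a tangent vector $\xi$ is $-\max\langle\uparrow,\xi\rangle$, where $\uparrow$ runs over the directions of geodesics from $x$ to $a$.

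\item[(A2)] A geodesic between two regular points consists of regular points \cite{Pet}.

\item[(A3)] Let $x_0$ be regular and $\e>0$. There are points $a_1,b_1,\dots,a_k,b_k$ such that, for all small $r$ and all $x\in\overline B(x_0,r)$, the comparison angles satisfy
\begin{equation}\label{strainer}
\tilde\angle a_jxb_j>\pi-\e,\qquad \tilde\angle a_ixa_j,\ \tilde\angle a_ixb_j,\ \tilde\angle b_ixb_j>\frac\pi2-\e\quad(i\ne j).
\end{equation}
Put $f_j=d(a_j,\cdot)-d(a_j,x_0)$ and $f_j'=d(b_j,\cdot)$. For small $r$, the map $f=(f_1,\dots,f_k)$ is a $(1+\vk)$-bi-Lipschitz homeomorphism of $B(x_0,r)$ onto an open subset of $\R^k$.

\item[(A4)] $\cH^k$-almost every point is regular and is joined to each $a_j$ by only one geodesic \cite{OS}.
\end{itemize}

Angles are at least as large as comparison angles, and triangles in a space of directions have perimeter at most $2\pi$. Hence \eqref{strainer} implies that the directions from $x$ to $a_1,\dots,a_k$ are orthogonal up to $2\e$, and that all directional derivatives of $f_j+f_j'$ are bounded by $\e$.

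\subsection{Heat kernels and waves}

The following facts hold on a compact ${\rm RCD}(K,N)$ space with $N<\infty$. Most of them are reviewed in \cite{HL}.

\begin{itemize}
\item[(R1)] Lipschitz functions are dense in $H^1(X)$. For such a function, $|\nabla u|$ equals the local Lipschitz constant almost everywhere \cite{Ch}. Almost every point has a Euclidean tangent cone \cite{MN}.

\item[(R2)] For $s>0$ there is $L$ such that $-\int\langle\nabla d(a,\cdot),\nabla\chi\rangle\,d\mu\le L\int\chi\,d\mu$ for all Lipschitz $\chi\ge0$ supported outside $B(a,s)$ \cite{Gig}.

\item[(R3)] The spectrum of $\Delta_X$ is discrete and its counting function grows at most polynomially. Normalized eigenfunctions are continuous and bounded by a power of $1+\la$, where $\la$ is the eigenvalue. The heat kernel is continuous, and $-4t\log H(x,y,t)\to d(x,y)^2$ as $t\to0$ \cite{JLZ,AHPT}.

\item[(R4)] The function $\cos(t\sqrt{\Delta_X})u$ is supported within distance $|t|$ of $\supp u$ \cite{CS,HL}.

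\item[(R5)] The class of such spaces with fixed $K,N$, a fixed diameter bound and unit mass is compact \cite{GMS}. If $X_i\to X$ in this class, $x_i\to x$, $y_i\to y$ and $t_i\to t>0$, then $H_{X_i}(x_i,y_i,t_i)\to H_X(x,y,t)$ \cite{AHT}.
\end{itemize}

In particular, the singular set of an admissible space is $\mu$-null.

\section{The density of the limit measure}\label{sec-density}

\begin{proposition}\label{prop-density}
Every element $(X,\mu)$ of $\overline{\fM}(n,\Lambda,D)$ is admissible.
\end{proposition}

The proof compares the volumes of the collapsing fibers. For a fixed Alexandrov space close to $X$, Fujioka \cite{Fuj} showed that sufficiently close fibers have almost equal volumes. We need an estimate that is uniform along the collapsing sequence, and obtain it by integrating over a fiber.

\begin{proof}
Let $(M_i,\mu_{M_i})\to(X,\mu)$. Then $X$ is an Alexandrov space, and condition (1) of Definition \ref{def-adm} follows from (R5). To prove (2), we may assume $k=\dim X\ge1$. Let $x_0$ be regular. Take $a_j,b_j$ as in (A3), let $L$ be the constant of (A1) for these points near $x_0$, and take $r$ so small that $Lr\le\e$.

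Lift $x_0,a_j,b_j$ to $M_i$, and let $x_i$ be the lift of $x_0$. For large $i$, \eqref{strainer} holds on $\overline B(x_i,r)$. We smooth the lifts of $f_j$ and $f_j'$ by Riemannian convolution \cite{GW}, with a radius that is small depending on $M_i$. Such a convolution preserves upper Hessian bounds up to an arbitrarily small error, and its gradient is close to an average of nearby gradients. We obtain smooth functions $F_j,F_j'$ on $\overline B(x_i,r)$, within $1/i$ of the lifts, such that
\[
\Hess F_j,\ \Hess F_j'\le2L,\qquad |\langle\nabla F_j,\nabla F_l\rangle-\delta_{jl}|\le\vk,\qquad|\nabla F_j+\nabla F'_j|\le\vk .
\]
Thus $F=(F_1,\dots,F_k)$ is a submersion. For large $i$, $|F|>r/2$ on $\p B(x_i,r)$ and $|F(x_i)|<r/4$. So $F$ is a proper submersion over $\Omega=\{y\in\R^k:|y|<r/4\}$, and its fibers $S_y$, $y\in\Omega$, are non-empty closed manifolds. Let $v(y)$ be the volume of $S_y$, and let $\vec m$ be its mean curvature vector.

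Below, $C$ depends only on $n$. The function $\psi=-\sum_j(F_j+F_j')$ satisfies $|\nabla\psi|\le\vk$ and $\Hess(\psi\pm F_j)\ge-CL$. For a smooth function $\chi$ and a fiber $S$ we have
\[
{\rm div}_S\nabla^S\chi=\tr_S\Hess\chi+\langle\vec m,\nabla\chi\rangle .
\]
Taking $\chi=F_j$, which is constant on $S$, gives $|\langle\vec m,\nabla F_j\rangle|\le\tr_S\Hess\psi+CL$. Taking $\chi=\psi$ and integrating over the closed manifold $S$ gives $\int_S\tr_S\Hess\psi\le\vk\int_S|\vec m|$. The vectors $\nabla F_j$ form an almost orthonormal normal frame. Therefore
\[
\int_{S_y}|\vec m|\le C\vk\int_{S_y}|\vec m|+CL\,v(y).
\]
For small $\e$ the first term on the right is absorbed. The first variation formula now yields $|\nabla v|\le CLv$, so that $\sup v\le e^{CLr}\inf v\le(1+\vk)\inf v$ on $\Omega$.

By the coarea formula there are $c_i>0$ such that $c_i\,dy\le F_*(\mu_{M_i}|_{B(x_i,r)})\le(1+\vk)c_i\,dy$ on $\Omega$. These measures converge weakly on $\Omega$ to $f_*(\mu|_{B(x_0,r)})$, which is finite and non-zero. Hence the limit satisfies the same inequalities with some $c>0$. Since $f$ is $(1+\vk)$-bi-Lipschitz, (2) follows.
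\end{proof}

\section{The metric tensor in distance coordinates}\label{sec-chart}

For a function $\psi$ on a set $S\subset\R^k$, let $\osc^*(\psi;S)$ be the infimum of $\sup_S(\psi-l)-\inf_S(\psi-l)$ over all affine functions $l$. We write $g^{ij}$ for the entries of the inverse of a matrix $g$.

\begin{definition}\label{def-control}
Let $\Omega\subset\R^k$ be an open ball, $g$ a measurable field of symmetric matrices on $\Omega$, and $\rho$ a measurable function on $\Omega$. The pair $(g,\rho)$ is \emph{$\theta$-controlled} if there is a convex $\theta$-Lipschitz function $\psi$ on $\Omega$ such that:
\begin{itemize}
\item[(i)] $\|g-I\|\le\theta$ and $|\rho-1|\le\theta$;
\item[(ii)] if $E$ is an open ellipsoid centered at $0$ and $x+10E\subset\Omega$, then
\[
|g_y(v,v)-g_z(v,v)|\le|v|\,\osc^*(\psi;x+10E)\quad\text{for all }y,z\in x+E,\ v\in E;
\]
\item[(iii)] the distributions $b^j=\p_i(\rho g^{ij})$ are measures, and $|b^j|\le\Delta_0\psi$.
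\end{itemize}
\end{definition}

This property passes to smaller balls. It is preserved by translations and dilations, with $\psi$ replaced by $s^{-1}\psi(x+s\,\cdot)$. It does not imply that $g$ or $\rho$ is continuous.

\begin{proposition}\label{prop-chart}
Let $(X,\mu)$ be admissible of dimension $k\ge1$, let $x_0$ be regular, and let $\theta>0$. There is a $(1+\theta)$-bi-Lipschitz homeomorphism $f$ from a neighborhood of $x_0$ onto a ball $\Omega\subset\R^k$ centered at $f(x_0)=0$, and a $\theta$-controlled pair $(g,\rho)$ on $\Omega$, such that in these coordinates
\[
d\mu=c\rho\,dx,\qquad|\nabla u|^2=g^{ij}\p_iu\,\p_ju\quad\text{for }u\in H^1(X),
\]
with a constant $c>0$.
\end{proposition}

\begin{proof}
Take $f$ as in (A3), and let $L$ serve in (A1) and (R2) for all the points $a_j,b_j$ near $x_0$. Choose $r$ so small that $Lr\le\e$ and, by admissibility, $f_*\mu=c\rho\,dx$ with $|\rho-1|\le\vk$. Let $\Omega=\{|x|<r/20\}$, and identify points with their coordinates. Below, $C$ and the constants in $O(\cdot)$ depend only on $k$.

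Call a point $y$ \emph{good} if it has the properties in (A4). At a good point, the first variation formula shows that $f$ has a linear differential $T_yX\to\R^k$, which is an isomorphism. Let $g_y$ be the push-forward of the Euclidean inner product of $T_yX$. Then $\|g_y-I\|\le\vk$. If a function $u$ is differentiable at $y$ in coordinates, the square of its local Lipschitz constant is $g^{ij}\p_iu\,\p_ju$. By (R1), this gives the formula for $|\nabla u|$. At a point which is not good, we define $g$ as the limit along some sequence of good points converging to it. It is then enough to check (ii) at good points.

\medskip\noindent\emph{Step 1: the control function.} This step is Perelman's argument \cite{Per}. Put
\[
\psi_0=-\sum_j(f_j+f'_j),\qquad L_1=(2k+1)L,\qquad\psi_1=\psi_0+2L_1|x|^2 .
\]
Both $\psi_0$ and $\psi_1$ are $\vk$-Lipschitz. Let $\gamma:[0,1]\to X$ be a geodesic from $y\in\Omega$ to $z\in\Omega$, and put $y_t=(1-t)y+tz$. Each function $\psi_0\pm f_j$ has second derivative at least $-L_1$ along unit speed geodesics, and $d(y,z)^2\le2|y-z|^2$. Hence
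\[
|\gamma(t)-y_t|\le\sqrt k\,\Big((1-t)\psi_0(y)+t\psi_0(z)-\psi_0(\gamma(t))+L_1t(1-t)|y-z|^2\Big).
\]
Replacing $\psi_0(\gamma(t))$ by $\psi_0(y_t)$ costs at most $\vk|\gamma(t)-y_t|$, which is absorbed on the left. The non-negativity of the left side then shows that $\psi_0+L_1|x|^2$ is convex on $\Omega$. Thus $\psi_1$ is convex, $\Delta_0\psi_1\ge L_1$, and
\begin{equation}\label{bend}
|\gamma(t)-y_t|\le2\sqrt k\,\big((1-t)\psi_1(y)+t\psi_1(z)-\psi_1(y_t)\big).
\end{equation}

\medskip\noindent\emph{Step 2: oscillation of $g$.} Let $x+10E\subset\Omega$ and $h=\osc^*(\psi_1;x+10E)$. If $y,z\in x+3E$, then $y_t\in x+10E$ for $-1\le t\le1$. By convexity, the bracket in \eqref{bend} is at most $2ht$. So $|\gamma(t)-y_t|\le Cht$, and consequently
\begin{equation}\label{chord}
d(y_s,y_t)=|s-t|\,d(y,z)+O(h),\qquad0\le s,t\le1 .
\end{equation}
If $y$ is good, the coordinate velocity $\dot\gamma(0)$ exists and equals $z-y+O(h)$. Its $g_y$-length is $d(y,z)$. Using also the first variation formula, we get
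\begin{equation}\label{first}
d(y,z)=|z-y|_{g_y}+O(h),\qquad
\frac{d}{ds}\Big|_{s=0^+}\frac{d(z,y+sv)^2}2=g_y(y-z,v)+O(h|v|).
\end{equation}

Now let $y,z\in x+E$ and $v\in E$. We claim that, for good $y$ and $z$,
\begin{equation}\label{oscg}
|g_y(v,v)-g_z(v,v)|\le Ch|v| .
\end{equation}
This is clear if $h\ge|v|$, so assume $h<|v|$. Apply \eqref{chord} to the segment from $z$ to $z+2v$. It shows that $d(\zeta,\zeta+v)=d(z,z+v)+O(h)$ for $\zeta=z+sv$, $0\le s\le1$. If $\zeta$ is good, the first formula in \eqref{first} gives
\begin{equation}\label{speed}
g_\zeta(v,v)=d(z,z+v)^2+O(h|v|).
\end{equation}
By the second formula, the function $\frac12d(y,\cdot)^2-\frac12d(y+v,\cdot)^2$ has derivative $g_\zeta(v,v)+O(h|v|)$ at $\zeta$ in the direction $v$. For almost every $z$, the point $z+sv$ is good for almost every $s$. Integrating in $s$, we obtain
\[
\tfrac12\big[d(y,z+v)^2+d(y+v,z)^2-d(y,z)^2-d(y+v,z+v)^2\big]=d(z,z+v)^2+O(h|v|).
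\]
By continuity this holds for all $y,z\in x+E$. The left side is symmetric in $y$ and $z$. Hence $d(y,y+v)^2=d(z,z+v)^2+O(h|v|)$, and \eqref{oscg} follows from \eqref{speed} with $s=0$.

\medskip\noindent\emph{Step 3: the divergence.} For Lipschitz $u$, let $\mathcal Au=\p_i(\rho g^{ij}\p_ju)$ in the sense of distributions. Then $b^j=\mathcal Af_j$. By (R2), $\mathcal A(\psi_0\pm f_j)\ge-CL$. Therefore $\mathcal A\psi_0$ and $b^j$ are locally finite measures, and
\[
|b|:=\sum_j|b^j|\le k\,(\mathcal A\psi_0+CL).
\]
Let $\psi_0^s,\psi_1^s$ be Euclidean mollifications at scale $s$. Since $D^2\psi_0^s\le D^2\psi_1^s$ and $D^2\psi_1^s\ge0$,
\[
\mathcal A\psi_0^s=\rho g^{ij}\p_i\p_j\psi_0^s+b^j\p_j\psi_0^s\le2\Delta_0\psi_1^s+\vk|b| .
\]
As $s\to0$, $\nabla\psi_0^s\to\nabla\psi_0$ boundedly and almost everywhere. So $\mathcal A\psi_0\le2\Delta_0\psi_1+\vk|b|$. Absorbing the last term and using $\Delta_0\psi_1\ge L_1$, we get $|b|\le C\Delta_0\psi_1$.

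Thus $\psi=C\psi_1$ satisfies (ii) and (iii), and it is $\theta$-Lipschitz if $\e$ is small.
\end{proof}

\section{Unique continuation for controlled coefficients}\label{sec-local}

In this section $B$ is the unit ball of $\R^k$, $Y=(x,t)\in\R^k\times\R$, and
\[
\cL u=\p_i(\rho g^{ij}\p_ju)-\rho\,\p_t^2u .
\]

\begin{theorem}\label{thm-local}
For every $k\ge1$ and $0<a_0<1$ there are $\theta,\eta>0$ with the following property. Let $(g,\rho)$ be $\theta$-controlled on $B$. Let $u\in C(\R;H^1(B))$ solve $\cL u=0$, with $\|u(t)\|_{H^1}=O(1+|t|)$. Let $\nu\in\R^k$ be a unit vector and $|a|\le a_0$. If
\[
u=0\quad\text{in }\{(x,t)\in B\times(-1,1):\ \nu\cdot x+at>\eta\},
\]
then $u=0$ in a neighborhood of the origin.
\end{theorem}

The proof occupies this section. It uses large parameters $N,\Gamma,\beta$ and small parameters $\sigma,r_0,\eta,\theta$. They are chosen in this order, each depending only on $k$, $a_0$ and the preceding ones. We always assume $\Gamma\sigma\le1$ and $\Gamma^2\theta\le1$. A further parameter $\tau$ tends to infinity, and the estimates are claimed for all sufficiently large $\tau$. We put
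\[
h=\sigma/\tau,\qquad z=z(Y)=\nu\cdot x+at .
\]
Unless stated otherwise, $C$ and $c$ are positive constants depending only on $k$, and $\|\cdot\|$ is the $L^2$ norm. We extend the function $\psi$ of Definition \ref{def-control} to a convex $\theta$-Lipschitz function on $\R^k$.

\subsection{The weight}

\begin{lemma}\label{lem-barrier}
There are $c_0=c_0(k)\in(0,\frac1{100})$ and a smooth convex function $\varphi$ on $\R^k$, with $\varphi(0)=0$, such that its Hessian $Q_x=D^2\varphi(x)$ satisfies the following for all $x$.
\begin{itemize}
\item[(a)] $|\nabla\varphi(x)-\tau x|\le\theta/h$.
\item[(b)] $\frac12Q_x\le Q_y\le2Q_x$ if $|y-x|_{Q_x}\le100c_0$.
\item[(c)] $\tau I\le Q_x\le C(\tau+\theta^2/h^2)I$.
\item[(d)] $\osc^*(\psi;\{y:|y-x|_{Q_x}<100c_0\})\le Ch$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $U(y)=\psi(y)/h+\tau|y|^2/2$ and $J(\la)=\log\int e^{\la\cdot y-U(y)}dy$. The function $J$ is smooth and superlinear. Its first three derivatives are the mean, the covariance and the third central moment of the log-concave probability measure $m_\la$ proportional to $e^{\la\cdot y-U(y)}dy$. Let $\varphi$ be the Legendre transform of $J$, minus its value at $0$. If $\la=\nabla\varphi(x)$, then $m_\la$ has mean $x$ and covariance $Q_x^{-1}$.

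Integration by parts gives $\la=\int\nabla U\,dm_\la=\tau x+h^{-1}\int\nabla\psi\,dm_\la$. This is (a).

For a log-concave measure, the $L^3$ norm of an affine function is at most $C$ times its $L^2$ norm \cite{Bor}. By H\"older's inequality,
\[
|D^3\varphi(x)[v,v',v']|=|D^3J(\la)[Q_xv,Q_xv',Q_xv']|\le C|v|_{Q_x}|v'|_{Q_x}^2 .
\]
Integrating this along the segment from $x$ to $y$, first with $v'=v=y-x$ and then with arbitrary $v'$, gives (b) for small $c_0$.

The lower bound in (c) is the Brascamp--Lieb inequality \cite{BL}: the covariance of $m_\la$ is at most $\tau^{-1}I$, because $U-\tau|y|^2/2$ is convex. Let $e$ be a unit eigenvector of $Q_x$ with eigenvalue $\ell^{-2}$, so that $\ell\le\tau^{-1/2}$. By (b) and (a),
\[
c_0/(2\ell)\le\big(\nabla\varphi(x+c_0\ell e)-\nabla\varphi(x)\big)\cdot e\le c_0\ell\tau+2\theta/h .
\]
This gives the upper bound in (c).

A log-concave probability density with mean $0$ and covariance $I$ lies between $c$ and $C$ on the ball of radius $1/9$ \cite[Theorem 5.14]{LV}. Hence $\osc^*U\le C$ on $\{|y-x|_{Q_x}\le1/9\}$. On this set $\tau|y-x|^2\le1$, and (d) follows if $100c_0\le1/9$.
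\end{proof}

Define
\begin{align*}
\Phi(Y)&=\tau z+N\big(\varphi(x)+\tfrac12\beta\tau z^2+\tfrac12\tau|Y|^2\big),&
q(Y)&=-\tau\big(\tfrac12N|x|^2+\tfrac12N|Y|^2+|Y|^2\big),\\
\Theta&=\Phi+q,&\Psi(Y)&=z+\tfrac12N\beta z^2-|Y|^2 .
\end{align*}
The Carleman weight is $\Theta$. By Lemma \ref{lem-barrier}(a), the function $\Theta-\tau\Psi=N(\varphi-\tau|x|^2/2)$ vanishes at the origin and is $(N\theta\tau/\sigma)$-Lipschitz. We choose $r_0<1/8$ so that
\begin{equation}\label{r0}
N\beta|z|\le1\quad\text{and}\quad|\nabla\Psi-(\nu,a)|\le(1-a_0)/100\qquad\text{for }|Y|\le2r_0,
\end{equation}
and then require
\begin{equation}\label{eta}
\eta=r_0^2/40,\qquad N\theta/\sigma\le\min\{\eta/10,\,(1-a_0)/100\}.
\end{equation}

The convex part $\Phi$ has Hessian $N\cQ_Y$, where
\[
\cQ_Y=Q_x+\beta\tau\,dz^2+\tau|dY|^2 .
\]
Let $B_s(Y_0)=\{Y:|Y-Y_0|_{\cQ_{Y_0}}<s\}$. By Lemma \ref{lem-barrier}, $\tau I\le\cQ_{Y_0}\le C\tau^2I$, and $\frac12\cQ_{Y_0}\le\cQ_Y\le2\cQ_{Y_0}$ for $Y\in B_{100c_0}(Y_0)$.

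\subsection{Local norms}

Fix $Y_0=(x_0,t_0)$ with $|Y_0|\le2r_0$. Let $l_0$ be the affine function tangent to $\Phi$ at $Y_0$, and put
\[
\Theta_0=l_0+q,\qquad\la=\nabla\Theta_0(Y_0)=\nabla\Theta(Y_0),\qquad D=\nabla_Y-\la .
\]
By \eqref{r0} and \eqref{eta}, $|\la-\tau(\nu,a)|\le\tau(1-a_0)/50$. In particular $|\la|\le2\tau$. Consider the constant coefficient operator $P=g^{ij}(x_0)D_iD_j-D_t^2$. Its symbol is
\[
p(\Xi)=g^{ij}(x_0)\zeta_i\zeta_j-\zeta_t^2,\qquad\zeta=\sqrt{-1}\,\Xi-\la,\quad\Xi=(\xi,\omega)\in\R^k\times\R .
\]
Let $|\cdot|_*$ be the norm dual to $\cQ_{Y_0}$, and define
\[
\tilde p(\Xi)=\max\{|p(\Xi+\alpha)|:\alpha\in\C^{k+1},\ |\alpha|_*\le1\},\qquad w(\Xi)=\tilde p(\Xi)+(|\omega|-\Gamma\tau)_+^2,
\]
\[
\|f\|_Z^2=\int w\,|\hat f|^2\,d\Xi,\qquad\|f\|_{Z^*}^2=\int w^{-1}|\hat f|^2\,d\Xi ,
\]
with the unitary Fourier transform.

It is often convenient to make a linear change of the variable $x$ after which $g(x_0)=I$ and $Q_{x_0}={\rm diag}(\ell_1^{-2},\dots,\ell_k^{-2})$. We call these \emph{adapted coordinates}, and put $\ell=\min_j\ell_j$. The change is close to an isometry. It affects Definition \ref{def-control} only by constant factors, because $D^2\psi\ge0$.

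If $|\alpha|_*\le1$, the first and second derivatives of $p$ in the direction $\alpha$ are bounded by $C\tilde p$. The covectors $dx_j/\ell_j$ and $\sqrt{\beta\tau}\,dz$ have dual norm at most $1$. The former give, in adapted coordinates,
\begin{equation}\label{w1}
|p|+\sum_{j=1}^k\frac{|\zeta_j|}{\ell_j}+\frac1{\ell^2}\le Cw .
\end{equation}
The derivative of $p$ in the direction $dz=(\nu,a)$ has modulus at least $2|g^{ij}(x_0)\nu_i\la_j-a\la_t|\ge(1-a_0)\tau$. This is where we use that the surface $z=0$ is non-characteristic. Therefore
\begin{equation}\label{w2}
w\ge w_{\min}:=c(1-a_0)\beta^{1/2}\tau^{3/2}.
\end{equation}
For large $\tau$ we have $\beta\tau\le w_{\min}\le\tau^2$. In adapted coordinates ${\rm Re}\,p=-|\xi|^2+|\la_x|^2+\omega^2-\la_t^2$. Since $|\omega|\le\Gamma\tau+w^{1/2}$, we get
\begin{equation}\label{w3}
|\zeta|^2\le C(w+\Gamma^2\tau^2),\qquad w\le C(\tau^2+|\Xi|^2).
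\end{equation}
So $Z$ is the space $H^1(\R^{k+1})$ with an equivalent norm.

As $p$ is quadratic, $\tilde p(\Xi+\alpha)\le C(1+|\alpha|_*)^2\tilde p(\Xi)$ for complex $\alpha$. For real $\alpha$ the same holds for $w$, because $\alpha_t^2\le2\beta\tau|\alpha|_*^2\le2w_{\min}|\alpha|_*^2$. For $\chi\in C_c^\infty(B_1(Y_0))$, let $|\chi|_{Y_0}$ be the $C^{k+3}$ norm of $\chi$ in coordinates orthonormal for $\cQ_{Y_0}$. Writing $\widehat{\chi f}$ as a convolution, we obtain
\begin{equation}\label{mult}
\|\chi f\|_Z\le C|\chi|_{Y_0}\|f\|_Z,\qquad\|\chi f\|_{Z^*}\le C|\chi|_{Y_0}\|f\|_{Z^*}.
\end{equation}

The next lemma is a form of H\"ormander's inequality \cite[Chapters VII and X]{Hor}.

\begin{lemma}\label{lem-horm}
If $f,\p_tf\in H^1$ and $\supp f\subset B_{5c_0}(Y_0)$, then
\[
\|f\|_Z\le C\|Pf\|_{Z^*}+C(\Gamma\tau)^{-1}\|\p_tf\|_Z .
\]
\end{lemma}

\begin{proof}
Translate so that $Y_0=0$. Fix $\Xi$, and let the maximum defining $\tilde p(\Xi)$ be attained at $\alpha_0$. The polynomial $s\mapsto p(\Xi+s\alpha_0)$ has at most two roots. So its modulus is at least $c\,\tilde p(\Xi)$ on some circle $|s|=s_0$ with $\frac14\le s_0\le\frac12$. The function $\hat f$ is entire. The maximum principle and the mean value inequality give
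\[
\tilde p(\Xi)^2|\hat f(\Xi)|^2\le C\sup_{|\alpha|_*\le1/2}|(p\hat f)(\Xi+\alpha)|^2\le C\int|(p\hat f)(\Xi+\alpha)|^2\,d\alpha,
\]
where $d\alpha$ is the normalized Lebesgue measure on $\{\alpha\in\C^{k+1}:|\alpha|_*\le1\}$. Now $(p\hat f)(\cdot+\alpha)$ is the Fourier transform of $e^{-\sqrt{-1}\,\alpha\cdot Y}Pf$. By \eqref{mult}, it follows that $\int\tilde p^2w^{-1}|\hat f|^2\le C\|Pf\|_{Z^*}^2$.

Where $\tilde p\ge w/2$ we have $w\le4\tilde p^2/w$. Elsewhere $|\omega|\ge\Gamma\tau$, so that $w\le(\Gamma\tau)^{-2}\omega^2w$.
\end{proof}

\subsection{Freezing the coefficients}

We use adapted coordinates in this subsection. Let $E=\{v:|v|_{Q_{x_0}}<10c_0\}$. By Lemma \ref{lem-barrier}(d), $\osc^*(\psi;x_0+10E)\le Ch$. Apply Definition \ref{def-control}(ii) with $v=c_0\ell_je_j$ and with $v=c_0(\ell_ie_i\pm\ell_je_j)$. On $x_0+E$, the matrix $A=g-I$ then satisfies $|A_{ij}|\le Ch(\ell_i^{-1}+\ell_j^{-1})$. Since $g^{-1}-I=-A+Ag^{-1}A$, we have on $x_0+E$
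\begin{equation}\label{coef}
|g^{ij}-\delta^{ij}|\le C\Big(\frac h{\ell_i}+\frac h{\ell_j}+\frac{h^2}{\ell^2}\Big),\qquad|g^{ij}-\delta^{ij}|\le C\min\Big\{\theta,\frac h\ell\Big\}.
\end{equation}

Subtract an affine function from $\psi$ so that the result is bounded by $Ch$ on $x_0+10E$. Let $\tilde\psi$ be the supremum of the supporting affine functions of the result at points of $x_0+E$. Then $\tilde\psi$ is convex on $\R^k$, $\Delta_0\tilde\psi=\Delta_0\psi$ on $x_0+E$, and
\begin{equation}\label{slopes}
|\p_j\tilde\psi|\le Ch/\ell_j\quad\text{on }\R^k .
\end{equation}
For continuous $f$ put $\|f\|_\psi^2=\iint|f|^2\,d(\Delta_0\tilde\psi)\,dt$. The measure $\Delta_0\tilde\psi$ can be singular. The following trace estimate handles it, and the gain of a power of $W\ell^2$ is essential.

\begin{lemma}\label{lem-trace}
If $f\in L^2$ and $\hat f$ vanishes outside $\{w\le2W\}$, then
\[
\|f\|_\psi^2\le ChW(W\ell^2)^{-1/3}\|f\|^2 .
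\]
Consequently $\|f\|_\psi\le Ch^{1/2}\|f\|_Z$ whenever $f\in L^2$ and $\hat f$ has compact support.
\end{lemma}

\begin{proof}
By \eqref{w1} we may assume $W\ell^2\ge c$. By \eqref{w3}, $f$ belongs to every Sobolev space. For $s>0$ let $\psi_s=e^{s\Delta_0}\tilde\psi$. This is a smooth convex function which satisfies \eqref{slopes}, and $0\le\Delta_0\psi_s\le Ch\ell^{-1}s^{-1/2}$. Put
\[
m(s)=\int\Delta_0\psi_s\,|f|^2\,dY,\qquad T_s=2\nabla\psi_s\cdot\nabla_x+\Delta_0\psi_s .
\]
The operator $S$ with symbol ${\rm Re}\,p$ is the sum of $\Delta_0$ and a real Fourier multiplier in $t$. The operator $T_s$ is skew-symmetric and commutes with that multiplier. Integration by parts gives Morawetz's identity
\[
2\,{\rm Re}\langle Sf,T_sf\rangle=-4\int D^2\psi_s(\nabla_xf,\nabla_x\bar f)\,dY+\int\Delta_0^2\psi_s\,|f|^2\,dY .
\]
The last integral is $m'(s)$, and $D^2\psi_s\ge0$. Hence $m'(s)\ge-2\|Sf\|\,\|T_sf\|$. We have $\|Sf\|\le2W\|f\|$. By \eqref{w1} and \eqref{slopes}, $\|T_sf\|\le C(hW+h\ell^{-1}s^{-1/2})\|f\|$. Integrating in $s$, we find
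\[
\|f\|_\psi^2\le\liminf_{s'\to0}m(s')\le Ch\big(\ell^{-1}s^{-1/2}+W^2s+W\ell^{-1}s^{1/2}\big)\|f\|^2\quad\text{for every }s>0 .
\]
The choice $s=\ell^2(W\ell^2)^{-4/3}$ proves the first claim. For the second, decompose $f$ dyadically according to the size of $w$, and sum the geometric series $\sum(W\ell^2)^{-1/6}$ over dyadic $W\ge c\ell^{-2}$.
\end{proof}

Let $\cL_0=e^{\Theta_0}\cL e^{-\Theta_0}$.

\begin{lemma}\label{lem-pert}
If $f\in H^1$ and $\supp f\subset B_{5c_0}(Y_0)$, then
\[
\|(\cL_0-P)f\|_{Z^*}\le C\Big(\Gamma\sigma+\Gamma^2\theta+\frac{N\Gamma}{(1-a_0)\beta^{1/2}}\Big)\|f\|_Z .
\]
\end{lemma}

\begin{proof}
Let $\cL_\la=D_i\rho g^{ij}D_j-\rho D_t^2$. The operator $\cL_0$ is obtained from $\cL_\la$ by replacing $\la$ with $\la+\nabla q(Y)-\nabla q(Y_0)$. On $\supp f$ this changes $\la$ by at most $CN\tau^{1/2}$. Hence
\[
|\langle(\cL_0-\cL_\la)f,v\rangle|\le CN\tau^{1/2}\big(\|Df\|\|v\|+\|f\|\|\zeta\hat v\|\big)+CN^2\tau\|f\|\|v\| .
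\]
By \eqref{w2} and \eqref{w3}, $\|v\|\le w_{\min}^{-1/2}\|v\|_Z$ and $\|\zeta\hat v\|\le C\Gamma\tau w_{\min}^{-1/2}\|v\|_Z$, and likewise for $f$. So the right side is at most $CN\Gamma\tau^{3/2}w_{\min}^{-1}\|f\|_Z\|v\|_Z$. This is the last term in the lemma.

Next choose a smooth function $\chi(x)$ supported in $x_0+E$, with $0\le\chi\le1$, $|\p_j\chi|\le C/\ell_j$, and $\chi=1$ for $|x-x_0|_{Q_{x_0}}\le6c_0$. Then $(\cL_\la-P)f=Rf$, where
\begin{equation}\label{Rdiv}
Rf=D_i\big(\chi(\rho g^{ij}-\delta^{ij})D_jf\big)-\chi(\rho-1)D_t^2f .
\end{equation}
We shall prove
\begin{equation}\label{Rbound}
|\langle Rf,v\rangle|\le C(\Gamma\sigma+\Gamma^2\theta)\|f\|_Z\|v\|_Z
\end{equation}
for all $f,v\in H^1(\R^{k+1})$, with no condition on supports. As $R:H^1\to H^{-1}$ is bounded, we may assume that $\hat f$ and $\hat v$ have compact support.

For $W=2^{-m}\tau^2$, $m\ge1$, let $f_W$ be the part of $f$ with frequencies in $\{W\le w<2W\}$. Let $f_{\tau^2}$ be the part with frequencies in $\{w\ge\tau^2\}$. Decompose $v$ in the same way, and write $v_{\ge W}=\sum_{W'\ge W}v_{W'}$ and $f_{>W}=\sum_{W'>W}f_{W'}$. Then
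\begin{equation}\label{split}
\langle Rf,v\rangle=\langle Rf_{\tau^2},v_{\tau^2}\rangle+\sum_{W<\tau^2}\langle Rf_W,v_{\ge W}\rangle+\sum_{W<\tau^2}\langle f_{>W},R^*v_W\rangle .
\end{equation}
On $\{w\ge\tau^2\}$ we have $|\zeta|^2\le C\Gamma^2w$. So, by \eqref{Rdiv}, the first term is at most $C\Gamma^2\theta\|f\|_Z\|v\|_Z$.

In the two sums, all derivatives are placed on the factor with the smaller value of $w$. For $W<\tau^2$, expand
\[
Rf_W=F_W+\chi\,b^jD_jf_W,
\]
where
\[
F_W=\chi\rho(g^{ij}-\delta^{ij})D_iD_jf_W+\chi(\rho-1)Pf_W+(\p_i\chi)(\rho g^{ij}-\delta^{ij})D_jf_W .
\]
On the frequency support of $f_W$ we have $|\zeta|\le C\Gamma\tau$, and $h\Gamma\tau=\Gamma\sigma\le1$. By \eqref{w1} and \eqref{coef}, the three terms of $F_W$ have $L^2$ norms at most $CW\|f_W\|$ times $\Gamma\sigma$, $\theta$ and $\theta+\Gamma\sigma$, respectively. For the third term we have written $\rho g^{ij}-\delta^{ij}=(\rho-1)\delta^{ij}+\rho(g^{ij}-\delta^{ij})$. Therefore
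\[
\sum_{W<\tau^2}|\langle F_W,v_{\ge W}\rangle|\le C(\Gamma\sigma+\theta)\sum_{W\le W'}\Big(\frac W{W'}\Big)^{1/2}\|f_W\|_Z\|v_{W'}\|_Z\le C(\Gamma\sigma+\theta)\|f\|_Z\|v\|_Z .
\]
For the remaining term, use $\chi|b^j|\le C\Delta_0\tilde\psi$ and both parts of Lemma \ref{lem-trace}:
\begin{align*}
\sum_{W<\tau^2}|\langle\chi b^jD_jf_W,v_{\ge W}\rangle|
&\le C\sum_{W<\tau^2}\sum_j\|D_jf_W\|_\psi\|v_{\ge W}\|_\psi\\
&\le Ch\Gamma\tau\sum_{W<\tau^2}(W\ell^2)^{-1/6}\|f_W\|_Z\|v\|_Z\le C\Gamma\sigma\|f\|_Z\|v\|_Z .
\end{align*}

The adjoint $R^*$ has the form \eqref{Rdiv} with $\la$ replaced by $-\la$. This replaces $p$ by its complex conjugate and leaves $w$ unchanged. So the second sum in \eqref{split} satisfies the same bound, and \eqref{Rbound} follows.
\end{proof}

\subsection{Comparison of neighboring ellipsoids}

We now let the center vary, and indicate it by a subscript when necessary. Fix a smooth profile $\chi^0$ which equals $1$ on $(-\infty,1]$ and $0$ on $[3,\infty)$, and put $\chi_{s,Y_0}(Y)=\chi^0(|Y-Y_0|^2_{\cQ_{Y_0}}/s^2)$. Let $c_1=c_0/100$. For $G\in H^1_{loc}(B\times\R)$ define
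\[
[G]_{Y_0}=\big\|\chi_{c_1,Y_0}\,e^{\Theta_0}G\big\|_{Z_{Y_0}},\qquad[G]^*_{Y_0}=\sup\{[G]_{Y_1}:\ Y_1\in B_{5c_0}(Y_0)\}.
\]

\begin{lemma}\label{lem-transfer}
Let $|Y_0|\le r_0$ and $\chi\in C_c^\infty(B_{5c_0}(Y_0))$. Then
\[
\|\chi e^{\Theta_0}G\|_{Z_{Y_0}}\le Ce^{CN}|\chi|_{Y_0}[G]^*_{Y_0}.
\]
If $\chi=0$ on $B_{c_0}(Y_0)$, then the factor $e^{CN}$ can be replaced by $e^{-cN}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{wcomp}
w_{Y_0}\le CN^2w_{Y_1}\quad\text{for }Y_1=(x_1,t_1)\in B_{5c_0}(Y_0).
\end{equation}
Use adapted coordinates at $Y_1$, and let $\zeta$, $\ell_j$, $|\cdot|_*$ and $w$ refer to $Y_1$. We have $|\nabla\Theta(Y_0)-\nabla\Theta(Y_1)|_*\le CN$. So for each $\alpha$ in the definition of $\tilde p_{Y_0}$ there is $\alpha'$ with $|\alpha'|_*\le CN$ and
\[
p_{Y_0}(\Xi+\alpha)=p_{Y_1}(\Xi+\alpha')+(g^{ij}(x_0)-\delta^{ij})\zeta'_i\zeta'_j,\qquad\zeta'=\zeta+\sqrt{-1}\,\alpha' .
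\]
The first term is at most $CN^2w$. Also $|\alpha'_j|\le CN(\ell_j^{-1}+\sqrt{\beta\tau})$ and $|\alpha'|\le CN\tau$. With \eqref{w1} and \eqref{w2}, this gives $\sum_j|\zeta'_j|/\ell_j\le CNw$ and $|\zeta'|\le|\zeta|+CN\tau$. The bounds \eqref{coef} for the center $Y_1$ apply at $x_0$.

If $w\le\tau^2$, then $|\zeta'|\le CN\Gamma\tau$, and the second term is at most $C(Nh|\zeta'|+h^2|\zeta'|^2)w\le CN^2w$. If $w\ge\tau^2$, it is at most $C\theta|\zeta'|^2\le C\theta\Gamma^2N^2w\le CN^2w$. This proves \eqref{wcomp}.

Write $\chi=\sum_{m\ge1}\chi_m$, with at most $C$ terms, where $|\chi_m|_{Y_0}\le C|\chi|_{Y_0}$ and $\chi_m$ is supported in $\{|Y-Y_m|_{\cQ_{Y_0}}\le c_1/2\}$ for some $Y_m\in\supp\chi$. Then $\chi_{c_1,Y_m}=1$ on $\supp\chi_m$. Let $l_m$ be the affine function tangent to $\Phi$ at $Y_m$, and let $d_m=|Y_m-Y_0|_{\cQ_{Y_0}}$. We have
\[
\chi_me^{\Theta_0}G=\big(\chi_me^{l_0-l_m}\big)\cdot\chi_{c_1,Y_m}e^{l_m+q}G .
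\]
On $\supp\chi_m$,
\[
l_0-l_m=-(\Phi-l_0)(Y_m)+\big(\nabla\Phi(Y_0)-\nabla\Phi(Y_m)\big)\cdot(Y-Y_m)\le-\tfrac14Nd_m^2+Nd_mc_1 .
\]
This is always at most $CN$, and it is at most $-Nc_0^2/5$ if $d_m\ge c_0$. The gradient of $l_0-l_m$ has dual norm at most $CN$. The lemma now follows from \eqref{mult} and \eqref{wcomp}, since powers of $N$ are absorbed in the exponentials.
\end{proof}

Put $C_*=e^{20}$.

\begin{proposition}\label{prop-max}
The parameters can be chosen so that the following holds for large $\tau$. If $G,\p_tG\in H^1_{loc}(B\times\R)$, $\cL G=0$ and $|Y_0|\le r_0$, then
\[
[G]_{Y_0}\le\tfrac14[G]^*_{Y_0}+\tfrac14\big[(C_*\tau)^{-1}\p_tG\big]^*_{Y_0}.
\]
\end{proposition}

\begin{proof}
Whatever $N$ and $\Gamma$ are, we can choose $\beta$, $\sigma$ and $\theta$ so that the constant in Lemma \ref{lem-pert} is smaller than any given $c(k)$. Then Lemma \ref{lem-horm} holds with $\cL_0$ in place of $P$. Moreover $\|\cL_0f\|_{Z^*}\le2\|f\|_Z$ for $f$ supported in $B_{5c_0}(Y_0)$, because $|p|\le w$.

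Let $\chi=\chi_{2c_0,Y_0}$ and $f=\chi e^{\Theta_0}G$. Choose $\chi'\in C_c^\infty(B_{5c_0}(Y_0))$ which vanishes on $B_{c_0}(Y_0)$, equals $1$ near $\supp\nabla\chi$, and has $|\chi'|_{Y_0}\le C$. Put $f'=\chi'e^{\Theta_0}G$. Since $\cL_0(e^{\Theta_0}G)=0$ and the commutator $[\cL_0,\chi]$ is supported in $\supp\nabla\chi$,
\[
\cL_0f=\cL_0(\chi f')-\chi\cL_0f' .
\]
By \eqref{mult} and the second part of Lemma \ref{lem-transfer},
\[
\|\cL_0f\|_{Z^*}\le C\|f'\|_Z\le Ce^{-cN}[G]_{Y_0}^* .
\]
Next,
\[
\p_tf=(\p_t\chi+\chi\p_t\Theta_0)e^{\Theta_0}G+\chi e^{\Theta_0}\p_tG .
\]
Here $|\p_t\chi+\chi\p_t\Theta_0|_{Y_0}\le C(\sqrt{\beta\tau}+\tau+N\sqrt\tau)\le C\tau$. We apply the first part of Lemma \ref{lem-transfer} to both terms and obtain
\[
[G]_{Y_0}\le C\|f\|_Z\le Ce^{-cN}[G]^*_{Y_0}+\frac{Ce^{CN}}\Gamma\Big([G]^*_{Y_0}+\big[(C_*\tau)^{-1}\p_tG\big]^*_{Y_0}\Big).
\]
The constants depend only on $k$. It remains to choose $N$ large, and then $\Gamma$ large.
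\end{proof}

\subsection{Proof of Theorem \ref{thm-local}}

Here $C$ may also depend on $u$ and on the parameters, but not on $\tau$. Define
\[
G(x,t)=\Big(\frac{2\tau}{\pi\eta}\Big)^{1/2}\int_\R e^{-2\tau(t-s)^2/\eta}\,u(x,s)\,ds,\qquad G_j=(C_*\tau)^{-j}\p_t^jG,\qquad J=\lfloor\eta\tau\rfloor .
\]
The coefficients do not depend on $t$, so $\cL G_j=0$ for all $j$. As $\tau\to\infty$, $G\to u$ in $L^2_{loc}$.

The function $G$ is entire in $t$. For $|{\rm Im}\,t|\le\eta$, the modulus of the Gaussian is at most $e^{2\eta\tau}e^{-2\tau({\rm Re}\,t-s)^2/\eta}$. Cauchy's estimate on discs of radius $\eta$, together with $j!\le2(\eta\tau)^j$ for $j\le J+1$, gives
\begin{equation}\label{Gj}
\|G_j(\cdot,t)\|_{H^1(B)}\le CC_*^{-j}e^{2\eta\tau},\qquad t\in[-1,1],\quad0\le j\le J+1 .
\end{equation}
If $|Y|\le2r_0$ and $z(Y)>6\eta$, then $u(x,s)=0$ for $|s-t|\le5\eta$. In this region the Gaussian contributes an additional factor $e^{-32\eta\tau}$. So the local $H^1$ norms of $G_j$, $j\le J$, are at most $\tau^Ce^{-30\eta\tau}$ there.

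Let $\mathcal D=\{|Y|\le r_0,\ z\le7\eta\}$, and let $\mathcal D'$ be its Euclidean $\eta/10$-neighborhood. Put
\[
\mathcal S=\sup\{[G_j]_{Y_0}:\ Y_0\in\mathcal D',\ 0\le j\le J\}.
\]
The balls $B_{5c_0}(Y_0)$ have Euclidean diameter at most $\tau^{-1/2}$. For $Y_0\in\mathcal D'$ we therefore have $z\le8\eta$ on these balls. By \eqref{r0} and \eqref{eta},
\[
\Theta_0\le\Theta\le\tau(13\eta-|Y|^2)
\]
there. By \eqref{w3}, $[G_j]_{Y_0}$ is at most $\tau^C\sup e^{\Theta}$ times the $H^1$ norm of $G_j$, with the supremum and the norm taken over $B_{2c_1}(Y_0)$. In particular $\mathcal S<\infty$. We distinguish four cases.
\begin{itemize}
\item If $j=J$, then \eqref{Gj} gives $[G_j]_{Y_0}\le\tau^Ce^{(13+2-20)\eta\tau}$.
\item If $|Y_0|>r_0$, then $|Y|^2\ge r_0^2/2=20\eta$ on the ball, and \eqref{Gj} gives the same bound.
\item If $z(Y_0)>7\eta$, then $[G_j]_{Y_0}\le\tau^Ce^{(13-30)\eta\tau}$.
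\item In the remaining case $Y_0\in\mathcal D$ and $j<J$. Proposition \ref{prop-max}, applied to $G_j$, gives $[G_j]_{Y_0}\le\mathcal S/2$.
\end{itemize}
Consequently $\mathcal S\le e^{-4\eta\tau}$ for large $\tau$.

Now let $|Y_0|\le\eta$, so that $Y_0\in\mathcal D$. On $B_{c_1}(Y_0)$ we have $\Theta_0\ge\Theta-C\ge-2\eta\tau$. As $w\ge1$, it follows that $\|G\|_{L^2(B_{c_1}(Y_0))}\le e^{-2\eta\tau}$. Each of these balls contains a Euclidean ball of radius $c/\tau$ about its center, so $\tau^C$ of them cover $\{|Y|<\eta\}$. Hence $\|G\|_{L^2(\{|Y|<\eta\})}\to0$, and $u=0$ in $\{|Y|<\eta\}$. \qed

\section{From the heat data to the metric-measure structure}\label{sec-inverse}

\subsection{Unique continuation in the domain of influence}

\begin{proof}[Proof of Theorem \ref{thm-uc}]
We may assume $\dim X\ge1$. After mollifying in $t$, which shortens $T$ by an arbitrarily small amount, we may assume that $u\in C(\R;H^1(X))$ with at most linear growth. For $y\in X$, let $T(y)\in[0,\infty]$ be the supremum of all $s$ such that $u$ vanishes in a neighborhood of $\{y\}\times[-s,s]$, with $T(y)=0$ if there is no such $s$. Then $T(y)\ge T$ for $y\in V$.

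Fix $a_0<1$ and let $\theta\le1-a_0$ be as in Theorem \ref{thm-local}. Consider a chart $\Omega=\{|x|<R\}$ given by Proposition \ref{prop-chart}. In this chart $\cL u=0$. We claim that
\begin{equation}\label{step}
T(y')\ge T(y)-|y-y'|/a_0\qquad\text{for }|y|,|y'|<R/10 .
\end{equation}
Let $|t_0|+|y-y'|/a_0<s<T(y)$. We must show that $u$ vanishes near $(y',t_0)$. For small $\e>0$, put
\[
\kappa(x,t)=|x-y|+a_0\sqrt{(t-t_0)^2+\e^2}.
\]
The set $\mathcal K=\{\kappa\le\kappa(y',t_0)\}$ is a compact subset of $\Omega\times(-s,s)$. Suppose that it meets $\supp u$, and let $(x_1,t_1)$ minimize $\kappa$ on $\mathcal K\cap\supp u$. Since $s<T(y)$, we have $x_1\ne y$. So $\kappa$ is smooth near $(x_1,t_1)$, and its gradient there is $-(\nu,a)$ with $|\nu|=1$ and $|a|<a_0$. Moreover $u=0$ in $\{\kappa<\kappa(x_1,t_1)\}$.

For small $r>0$, the function $u(x_1+rx,t_1+rt)$ therefore satisfies the hypotheses of Theorem \ref{thm-local}. It vanishes near the origin, which contradicts $(x_1,t_1)\in\supp u$. This proves \eqref{step}.

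Let $x\in X$ and $y\in V$ be regular points. By (A2), a geodesic from $y$ to $x$ consists of regular points. By compactness, it can be divided into finitely many arcs to each of which \eqref{step} applies. Adding these inequalities gives
\[
T(x)\ge T-(1+\theta)\,d(x,y)/a_0 .
\]
Let $a_0\to1$ and take the infimum over regular $y\in V$, which are dense in $V$. We obtain $T(x)\ge T-d(x,V)$ for every regular $x$. The singular set is $\mu$-null, so the theorem follows.
\end{proof}

\subsection{Reconstruction of the space}

We use the boundary control method \cite{Bel,BK} in the algebraic form of Belishev and Demchenko \cite{BD}, in which the space is the spectrum of an algebra generated by distance functions. This form needs no coordinates.

\begin{proof}[Proof of Theorem \ref{thm-unique}]
Write $B=B_X(p,r)$ and $B'=B_{X'}(p',r)$.

\medskip\noindent\emph{Step 1: the balls.} By continuity, the heat kernels agree at corresponding sample points for all $t>0$. By (R3), $d(z_\alpha,z_\beta)=d'(z'_\alpha,z'_\beta)$. So $z_\alpha\mapsto z'_\alpha$ extends to an isometry between the closures of $B$ and $B'$. It takes $p$ to $p'$, and hence restricts to an isometry $\iota:B\to B'$. We have $H(y,z,t)=H'(\iota y,\iota z,t)$ for $y,z\in B$ and $t>0$.

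\medskip\noindent\emph{Step 2: a unitary operator.} Let $\Pi_\la(x,y)$ be the kernel of the projection onto $\ker(\Delta_X-\la)$. Since $H=\sum_\la e^{-\la t}\Pi_\la$, the uniqueness of Dirichlet series gives
\[
\Pi_\la(y,z)=\Pi'_\la(\iota y,\iota z),\qquad y,z\in B,\quad\la\ge0 .
\]
The left side is the inner product of $\Pi_\la(\cdot,y)$ and $\Pi_\la(\cdot,z)$. These functions span $\ker(\Delta_X-\la)$. Indeed, an element $\phi$ of this space which is orthogonal to all of them vanishes on $B$. Then $\phi=0$, by Theorem \ref{thm-uc} applied to $\cos(t\sqrt\la)\phi$ with $T>\diam X$. The same holds on $X'$.

Hence $\Pi_\la(\cdot,y)\mapsto\Pi'_\la(\cdot,\iota y)$ defines a unitary operator $\mathcal U:L^2(X)\to L^2(X')$. It intertwines $\Delta_X$ and $\Delta_{X'}$, and $\mathcal U1=1$ because $\Pi_0=1$. For a rapidly decreasing function $m$ and $f\in L^2(X)$, the eigenfunction expansion of $m(\Delta_X)f$ converges uniformly by (R3). Thus
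\begin{equation}\label{trace}
\big(m(\Delta_{X'})\,\mathcal Uf\big)(\iota y)=\big(m(\Delta_X)f\big)(y),\qquad y\in B .
\end{equation}

\medskip\noindent\emph{Step 3: distance functions.} Let $z\in B$ and $T>0$. A function $f\in L^2(X)$ vanishes on $B(z,T)$ if and only if the following holds: for each $s<T$, the wave $\cos(t\sqrt{\Delta_X})f$ vanishes in $V\times(-s,s)$ for some neighborhood $V\subset B$ of $z$. One implication is (R4), and the other is Theorem \ref{thm-uc}.

The wave vanishes in $V\times(-s,s)$ if and only if $m(\Delta_X)f=0$ on $V$ for all functions
\[
m(\la)=\int\chi(t)\cos(t\sqrt\la)\,dt,\qquad\chi\in C_c^\infty(-s,s).
\]
By \eqref{trace}, $f$ therefore vanishes on $B(z,T)$ if and only if $\mathcal Uf$ vanishes on $B(\iota z,T)$. So $\mathcal U$ intertwines multiplication by the indicator functions of these two balls. Integrating in $T$, we obtain the identity of multiplication operators
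\begin{equation}\label{eikonal}
\mathcal U\,d(z,\cdot)\,\mathcal U^{-1}=d'(\iota z,\cdot),\qquad z\in B .
\end{equation}

\medskip\noindent\emph{Step 4: the isometry.} The functions $d(z,\cdot)$, $z\in B$, separate the points of $X$. Indeed, suppose they all agree at $x$ and $\tilde x$. If $x\in B$, take $z=x$. Otherwise take $z\in B\setminus\{p\}$ on a geodesic from $p$ to $x$. The part of this geodesic from $p$ to $z$, followed by a geodesic from $z$ to $\tilde x$, is a geodesic of the same length. Since geodesics do not branch, $x=\tilde x$.

By the Stone--Weierstrass theorem, these functions and the constants generate $C(X)$. The same is true on $X'$. The measures have full support, so the norm of a multiplication operator by a continuous function is its supremum norm. By \eqref{eikonal}, conjugation by $\mathcal U$ is thus an isomorphism of the algebra $C(X)$ onto $C(X')$. Hence there is a homeomorphism $F:X\to X'$ with
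\[
\mathcal U\,(f\circ F)\,\mathcal U^{-1}=f,\qquad f\in C(X').
\]
Applying this to the function $1$ gives $\mathcal U(f\circ F)=f$. It follows that
\[
\int_Xf\circ F\,d\mu=\langle f\circ F,1\rangle=\langle f,1\rangle=\int_{X'}f\,d\mu',
\]
that is, $F_*\mu=\mu'$. As $\mathcal U$ intertwines the heat semigroups, $H'(Fx,Fy,t)=H(x,y,t)$ for all $x,y\in X$. By (R3), $F$ is an isometry. Finally, \eqref{eikonal} says that $d'(\iota z,Fx)=d(z,x)$. Taking $x=z$ shows that $F=\iota$ on $B$.
\end{proof}

\section{Stability of the inverse problem}\label{sec-stability}

The passage from uniqueness to stability is the compactness argument of \cite{AKKLT,KLLY}.

\begin{proof}[Proof of Theorem \ref{thm-stable}]
Let $\omega_0(\delta)$ be the supremum of $d_{pmGH}$ over all pairs which satisfy the hypotheses for the value $\delta$. This function is bounded. It suffices to prove that $\omega_0(\delta)\to0$ as $\delta\to0$, for then $\omega_0$ has a strict majorant $\omega$ of the required kind.

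Suppose that this fails. Then there are $\e>0$, numbers $\delta_i\to0$, and spaces $X_i,X_i'\in\overline\fM(n,\Lambda,D)$ which satisfy the hypotheses with $\delta_i$ and nets $(z_\alpha^i)$, $(z'^i_\alpha)$, but have $d_{pmGH}(X_i,X'_i)\ge\e$. Passing to a subsequence, we may assume that
\[
(X_i,p_i,\mu_i)\to(X,p,\mu),\qquad(X_i',p_i',\mu_i')\to(X',p',\mu').
\]
Realize each convergence inside a compact metric space. Passing to a further subsequence, we may assume that the finite sets $\mathcal R_i=\{(z^i_\alpha,z'^i_\alpha)\}_\alpha$ converge in the Hausdorff distance to a compact set $\mathcal R\subset X\times X'$. This set contains $(p,p')$. Since the spaces are geodesic, its two projections are the closed balls of radius $r$ about $p$ and $p'$.

Let $(y,y'),(z,z')\in\mathcal R$ and $t>0$. Approximate the two pairs by elements of $\mathcal R_i$, and approximate $t$ by elements of the time nets. By \eqref{close} and (R5),
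\[
H(y,z,t)=H'(y',z',t).
\]
By (R3), $\mathcal R$ is then the graph of an isometry between the closed balls, which takes $p$ to $p'$ and preserves the heat kernel.

The spaces $X$ and $X'$ are admissible by Proposition \ref{prop-density}. Apply Theorem \ref{thm-unique} to a dense sequence in $B_X(p,r)$ starting with $p$, and to its image. It shows that $(X,p,\mu)$ and $(X',p',\mu')$ are isomorphic. Hence $d_{pmGH}(X_i,X'_i)\to0$, which is a contradiction.
\end{proof}

\begin{remark}
The same proof applies to any compact family of pointed admissible spaces with common constants $K,N$. One example is the family of $n$-dimensional Alexandrov spaces with curvature at least $-\Lambda^2$, diameter at most $D$ and volume at least $v>0$, equipped with normalized Hausdorff measure. It is compact by the compactness and volume convergence theorems of \cite{BGP}.
\end{remark}

\end{document}
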